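# The sharp waist inequality for complete three-manifolds with positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complete three-manifold with scalar curvature $R\ge 6$ carries a proper Morse function whose level set components have area less than $4\pi+\varepsilon$ and diameter less than $7$. The constant $4\pi$ is optimal. We also prove the genus bound conjectured by Liokumovich and Wang.

## 1. Results

A *leaf* of a Morse function is a connected component of a level set. It is *regular* if it contains no critical point. Three-manifolds are connected, but need not be orientable. Diameters of leaves are measured in the ambient manifold.

Gromov [G1, §3.10] conjectured that a complete three-manifold with $R\ge6$ has a singular foliation by surfaces of universally bounded area and diameter. The best previous results known to me are the following.

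| Source | Manifolds | Area | Diameter | Genus |
|---|---|---|---|---|
| Liokumovich–Wang [LW] | non-compact | $33\pi$ | $18\pi$ | bound conjectured |
| Liokumovich–Maximo [LM, Thm 1.1] | closed | $16\pi$, or $56\pi/3$ if non-orientable | $26\pi/3$ | $\le2$ |
| [LM, Thm 1.3], map to a graph | closed | $16\pi/3+\varepsilon$ | no bound | $\le 2$ |
| [G1] and [LM, Thm 1.3] | $S^3$, and $S^2\times S^1$ (circle-valued) | $4\pi+\varepsilon$ | no bound | $0$ |

On closed manifolds, Marques and Neves [MN] proved a sharp sweepout bound when $\mathrm{Ric}>0$. Song [S] proved, without that assumption, that some minimal surface has area at most $4\pi$.

**Theorem A.** *Let $(M^3,g)$ be complete, compact or not, with $R\ge6$, and let $\varepsilon>0$. There is a proper Morse function $f:M\to[0,\infty)$ such that every leaf $\Gamma$ satisfies*
$$\operatorname{Area}(\Gamma)<4\pi+\varepsilon,\qquad \operatorname{diam}_M\Gamma<7 .$$
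*The constant $4\pi$ cannot be lowered, even for $M\cong\mathbb R^3$.*

**Theorem B.** *Under the same hypotheses there is a proper Morse function whose leaves satisfy*
$$\operatorname{Area}(\Gamma)<\tfrac{16}{3}\pi+\varepsilon,\qquad \operatorname{diam}_M\Gamma<7,$$
*and whose regular leaves are orientable surfaces of genus at most $2$, projective planes or Klein bottles.*

*If $M$ contains no two-sided projective plane and has no nontrivial lens space as a connected summand, then $16\pi/3$ can be replaced by $4\pi$. If $\pi_1(M)$ is torsion-free, then in addition all regular leaves are spheres.*

Theorem A gives the optimal area constant in the theorem of [LW] and lowers the diameter bound from $18\pi\approx56.5$ to $7$. Theorem B proves the genus conjecture of [LW]. Both also improve the known results for closed manifolds. I do not obtain area $4\pi$ and genus $2$ simultaneously for every $M$, and I do not claim that $7$ is optimal.

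**Method.** As in [LM, LW], we first cut $M$ along stable minimal surfaces. In place of mean curvature flow we then iterate an outermost prescribed mean curvature problem. This resembles the scheme of [ATW]; a different discrete flow appears in [LMR]. We foliate the region between consecutive steps by a function obtained from the Hahn–Banach theorem, with no loss in area or genus. This builds on Gromov's mean convex functions [G2] and on Harvey–Lawson duality [HL]. To reach $4\pi$ for every topology, we start the iteration from an *immersed* minimal sphere.

## 2. Conventions and quoted results

Surfaces are closed and embedded unless stated otherwise. For a surface with unit normal $\nu$, put $H=\operatorname{div}\nu$ and $q=|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)$. The normal graph of $tu$ has mean curvature
$$H-t(\Delta u+qu)+O(t^2).\tag{2.1}$$

An *$h$-surface* is a two-sided surface with $H=h$. It is *stable* if $\int|\nabla\phi|^2-(q+\partial_\nu h)\phi^2\ge0$ for all $\phi$. A *neck* is a connected minimal surface that is either two-sided and stable, or one-sided with stable two-sided double cover.

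**(Q1) Bumpy metrics** [W, Thm 3.1]. Let $U$ be open. For a generic metric agreeing with a given one outside $U$, no closed connected immersed minimal surface meeting $U$ has a nonzero Jacobi field.

By scaling, it suffices to prove the existence statements when $R>6$, with $\varepsilon=0$ and with $D=6.99$ in place of $7$. Multiply $g$ by a function slightly larger than $1$, and apply (Q1) successively on a locally finite cover by balls. This gives a bumpy metric $g'\ge g$ with $R>6$, and bounds for $g'$ imply the same bounds for $g$. **We therefore assume that $g$ is bumpy and $R>6$.**

**(Q2) The Schoen–Yau estimate** [SY]; see also [LM, Thm 2.3]. Let $\Gamma$ be a connected surface with Gauss curvature $K$, and let $\lambda>0$. Suppose that $\int|\nabla\phi|^2+K\phi^2\ge\lambda\int\phi^2$ for all $\phi$ supported in some intrinsic ball of radius greater than $2\pi/\sqrt{3\lambda}$. Then $\operatorname{diam}\Gamma\le2\pi/\sqrt{3\lambda}$. (The proof uses stability only through this inequality.) Taking $\phi=1$ then shows that $\Gamma$ is $S^2$ or $\mathbb{RP}^2$, with area at most $4\pi/\lambda$.

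Call $h$ *$c$-admissible* if $h=c\tan\theta$, where $\theta$ is smooth, $0\le\theta<\pi/2$ and $|\nabla\theta|<3c/4$. Then $|\nabla h|\le\frac34(h^2+c^2)$. The Gauss equation gives $q\ge\frac12R+\frac34H^2-K$. So (Q2) applies, with $\lambda=3-\frac34c^2$, to any connected stable $h$-surface $\Gamma$ such that $R>6$ within distance $4$ of one of its points. Thus $\Gamma$ is $S^2$ or $\mathbb{RP}^2$, and
$$\begin{aligned}c=\tfrac32:&\quad \operatorname{diam}\Gamma<3.17;\\ c=\tfrac98:&\quad \operatorname{diam}\Gamma<2.6,\quad \operatorname{Area}(\Gamma)<2\pi .\end{aligned}\tag{2.2}$$

A two-sided $S^2$ or $\mathbb{RP}^2$ with the bounds in the second line is called *small*. Taking $h=0$ shows that necks in $M$, or their two-sided covers, are small.

**(Q3) Index one** [MN, Prop. A.1], [LM, Thm 2.1, Cor. 2.4]. Let $\Gamma$ be a connected two-sided minimal surface of index one, with $R>6$ within distance $7$ of one of its points. Then $\operatorname{diam}\Gamma\le4\pi/3<4.19$, by (Q2) applied to one of two disjoint balls. Its area is less than $4\pi$ if it is orientable of genus $0$ or $2$. Its area is less than $16\pi/3$ if it is a torus or a projective plane.

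**(Q4) Compactness.** Consider stable $h_k$-surfaces in a compact set, with bounded area and with $|h_k|+|\nabla h_k|$ bounded along them. They have bounded curvature, by the usual blow-up argument and the flatness of complete two-sided stable minimal surfaces in $\mathbb R^3$ [FS]. Hence a subsequence converges in $C^2$ to an immersed surface whose sheets may touch but do not cross.

In a bumpy manifold $X$ that is either $M$ or closed with $R>0$, choose a maximal family of disjoint necks. It is locally finite, since otherwise (Q2) and (Q4) would produce a Jacobi field. The components of $X$ cut along this family are called *blocks*. A block has strictly stable minimal boundary, and its interior contains no neck.

**(Q5) Min-max in a compact block.** Let $Y$ be a block of a closed bumpy three-manifold with $R>0$. Then $Y$ is a spherical space form or $\mathbb{RP}^2\times[0,1]$, with finitely many balls removed. Its interior contains a connected two-sided minimal surface of index one, which we call a *root*. In the first case the root is a Heegaard surface of minimal genus, which is $0$ for $S^3$, $1$ for lens spaces, and $2$ otherwise. In the second case it is a projective plane. This is established in the proof of [LM, Thm 2.7], using the min-max theory of [KLS].

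We also use three elementary facts.

**(E1)** Suppose two sheets with $H=h\ge0$ touch without crossing, and their normals point away from the region between them. Then they coincide locally, and $h=0$ on them. This is the strong maximum principle.

**(E2)** A connected surface with $H\ge0$ and $H\not\equiv0$ can be pushed slightly in the direction $-\nu$ so that $H>0$. Indeed, choose $v$ without critical points on $\{H=0\}$. For large $\Lambda$, the function $u=e^{\Lambda v}$ has $\Delta u+qu>0$ there. Now use (2.1).

**(E3)** Let $\phi>0$ be the first eigenfunction of an unstable two-sided minimal surface. The graphs of $t\phi$ foliate a neighbourhood of it. By (2.1), they have $H\ge\kappa|t|$ for some $\kappa>0$, with respect to the normal pointing toward the minimal surface.

## 3. Compact models of a block

The next lemma refines a result of Chen [C], which is based on work of Wang and Zhu [WZ]. The additional point is that the metric is unchanged on a given compact set.

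**Lemma 3.1.** *Every compact subset $C\subset M$ has a neighbourhood that embeds isometrically in a closed bumpy three-manifold with $R>0$.*

*Proof.* We may assume that $M$ is non-compact and $C$ is connected. Let $\rho\ge0$ be smooth and proper with $|\nabla\rho|\le1$. Take regular values $r_0\ll r_1$ with $C\subset\{\rho<r_0\}$. Fix a cutoff $\xi$ rising from $0$ to $1$ inside $(r_0+1,r_0+2)$. On $\{\rho<r_1\}$ put
$$k=\frac{2\xi(\rho)}{r_1-\rho},\qquad A=\{r_0+1\le\rho\le r_0+2\}.$$
Then $|\nabla k|\le k^2/2+\delta 1_A$, where $\delta\to0$ as $r_1\to\infty$.

Choose a smooth $h\ge-k$ on $\{r_0<\rho<r_1\}$ that equals $-k$ for $\rho\ge r_0+1$ and tends to $+\infty$ as $\rho\to r_0$. By [CL, Prop. 12], there is a smooth compact domain $\Omega\supset\{\rho\le r_0\}$, with boundary in this band, that minimizes the renormalized functional $\operatorname{Area}(\partial\Omega)-\int_\Omega h$. On $\partial\Omega$ we have $H=h\ge-k$.

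Compare $\Omega$ with $\Omega\setminus\{k\phi^2>t\}$ and integrate over $t>0$. The coarea formula gives
$$\int_{\partial\Omega}k\phi^2\le\int_\Omega\big(|\nabla(k\phi^2)|-k^2\phi^2\big)\le\int_\Omega\big(2|\nabla\phi|^2+\delta1_A\phi^2\big).$$
Put $\|\phi\|^2=\int_\Omega 4|\nabla\phi|^2+\frac14R\phi^2$. For small $\delta$ we obtain $2\int_{\partial\Omega}k\phi^2\le\|\phi\|^2$ and $\int_{\partial\Omega}k\le\delta\operatorname{Vol}A$.

The form $2\|\phi\|^2-2\int_{\partial\Omega}k\phi^2$ is therefore coercive. So for each constant $\sigma\ge0$ there is a unique solution $z\ge0$ of
$$-8\Delta z+\tfrac12Rz=0,\qquad 4\partial_\nu z=k(1+z)+\sigma .$$
For $\sigma=0$ we have
$$\|z\|^2\le2\int_{\partial\Omega}kz\le(2\delta\operatorname{Vol}A)^{1/2}\|z\|.$$
Take $\delta$ small, and then $\sigma>0$ small. By interior estimates, $z$ is as $C^2$-small as we wish on any fixed compact subset of $\{\rho<r_0\}$.

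Let $\zeta$ be a fixed cutoff that vanishes near $C$ and equals $1$ outside a compact subset of $\{\rho<r_0\}$. Then $w=1+\zeta z$ satisfies $-8\Delta w+Rw>0$ and $4\partial_\nu w+Hw>0$. Thus $w^4g$ has positive scalar curvature and strictly mean convex boundary.

Double the component of $\Omega$ containing $C$, and smooth the metric near the seam keeping $R>0$ ([GL1, Thm 5.7], [BH]). Finally, apply (Q1) outside a neighbourhood of $C$. ∎

Fix a maximal family $\mathcal S$ of disjoint necks in $M$, a block $N$, and a point $p\in\operatorname{int}N$. Distances in $N$ are intrinsic, so they dominate distances in $M$.

For each $j$, embed $B_M(p,j+20)$ in a closed manifold $X_j$ by Lemma 3.1. Extend the members of $\mathcal S$ contained in $B_M(p,j+15)$ to a maximal family in $X_j$. By (2.2) and the maximality of $\mathcal S$, the two families have the same members meeting $B_M(p,j+5)$. So if $N_j$ is the block of $X_j$ containing $p$, the balls $B(p,j)$ in $N$ and in $N_j$ coincide.

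Each $\pi_1(N_j)$ is finite. Hence **every connected two-sided surface in the interior of $N_j$ or $N$ separates**. For $N$, note that a surface and a loop crossing it once would both lie in some $N_j$. The *inner side* of such a surface is the closed side out of which $\nu$ points. For surfaces and points in $B(p,j)$, this notion is the same in $N$ and in $N_j$.

Choose a root in each $N_j$. Call $N$ *rooted* if, for some $j$, the root of $N_j$ meets $B(p,j-20)$. In that case (Q3) shows that this root and its $10$-neighbourhood lie in $B(p,j)\subset N$.

## 4. Trapped sets

A *region* in a block is a closed connected three-dimensional submanifold $W$ with boundary $\Sigma\sqcup\partial_-W$. Here $\Sigma$, the *top* of $W$, is a connected surface in the interior of the block. Each component of $\partial_-W$ is compact, and is either interior to the block or one of its boundary components. The normal $\nu$ points out of $W$ on $\Sigma$ and into $W$ on $\partial_-W$.

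Let $h\ge0$ be smooth on $W$, with
$$H>h\ \text{ on }\Sigma,\qquad H\le h\ \text{ on }\partial_-W.\tag{4.1}$$
Write $H_u=\operatorname{div}(\nabla u/|\nabla u|)$. A closed set $A$ with $\partial_-W\subset A\subset W\setminus\Sigma$ is *$h$-trapped* if
$$H_u(x)\le h(x)\tag{4.2}$$
whenever $x\in A\cap\operatorname{int}W$, $u$ is smooth, $\nabla u(x)\ne0$, and $u|_A$ has a local maximum at $x$. For example, (4.2) holds for a smooth domain whose boundary has outward mean curvature at most $h$. It also holds for a closed immersed minimal surface.

The following is a viscosity version of the trapped region theorem of Andersson–Metzger [AM] and Eichmair [E].

**Proposition 4.1.** *Suppose some $h$-trapped set has relatively compact complement in $W$. Then there is a largest $h$-trapped set $T$. The set $P=\overline{W\setminus T}$ is a compact connected manifold with boundary $\Sigma\sqcup\Sigma'$, where $\Sigma'$ is a possibly empty stable $h$-surface with normal pointing into $P$. Each component of $\Sigma'$ either lies in $\operatorname{int}W$ or is a component of $\partial_-W$.*

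*Proof.* **Step 1: existence.** Testing with $u=-\operatorname{dist}(\cdot,\Sigma)$ shows that all trapped sets avoid a fixed collar of $\Sigma$. Condition (4.2) passes to closures of unions. It also passes to upper limits of $(h+t)$-trapped sets as $t\to0$. In both cases, make the maximum strict by subtracting $\operatorname{dist}(x,\cdot)^4$, and use nearby maxima on the approximating sets. So the closure $T$ of the union of all trapped sets is trapped.

The set $W\setminus T$ is connected, because a component not containing $\Sigma$ could be added to $T$.

Assume $T\neq\emptyset$. Extend $W$ slightly beyond $\partial_-W$, and regard the added collars as part of $T$. By (4.1), condition (4.2) now holds on $\partial_-W$ as well. Put $s=\operatorname{dist}(\cdot,T)$.

**Step 2: $\Delta s\le h+Cs$ as distributions, where $s$ is positive and small.** Let a smooth function $\phi$ touch $s$ from below at $y$. Let $\gamma$ be a shortest geodesic from $T$ to $y$, starting at $x$. Then $\nabla\phi(y)=\gamma'$ and $\nabla^2\phi(\gamma',\gamma')\le0$.

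Define $\Phi(\exp_xv)=\exp_y(\mathcal Pv)$, where $\mathcal P$ is parallel transport along $\gamma$. Put $d(x')=\operatorname{dist}(x',\Phi(x'))$. The variation formulas for length give $\nabla d(x)=0$ and $\nabla^2d(x)\le Cs(y)g$.

The function $u=\phi\circ\Phi-d$ is nonpositive on $T$, vanishes at $x$, and has gradient $\gamma'$ there. By (4.2), the trace of $\nabla^2\phi(y)$ on $\gamma'^\perp$ is at most $h(x)+Cs(y)$. Hence $\Delta\phi(y)\le h(y)+Cs(y)$, after enlarging $C$. Since $s$ is locally semiconcave off $T$, Alexandrov's theorem gives the distributional inequality.

**Step 3: smooth approximation.** Fix a small $t>0$. Choose a small $\tau>0$ with $\Delta s\le h+t/2$ on $\{0<s<2\tau\}$. Minimize
$$\operatorname{Per}(E)+\int_{W\setminus E}(h+t)$$
among sets $E\supset\{s<\tau/2\}$, counting any perimeter on $\Sigma$. A minimizer $E_t$ has perimeter at most $\operatorname{Area}(\Sigma)$. It avoids a fixed collar of $\Sigma$, by the divergence theorem applied to the parallel surfaces, which have $H>h+t$.

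Let $\chi=1_{W\setminus E_t}$ and $\zeta=(\tau-s)_+$. Compare $E_t$ with $E_t\cup\{s<\sigma\}$ and integrate over $\sigma\in(0,\tau)$. This gives
$$\int_{\{s<\tau\}}\chi\ \ge\ \int\zeta\,|D\chi|+\int(h+t)\zeta\chi .$$
Now test the inequality for $\Delta s$ with $\zeta\chi$, approximating $\chi$ strictly in $BV$ by smooth functions. This gives
$$\int_{\{s<\tau\}}\chi\ \le\ \int\zeta\,|D\chi|+\int(h+t/2)\zeta\chi .$$
So $\zeta\chi=0$ almost everywhere, and the constraint is inactive. By interior regularity, $\partial E_t$ is a smooth stable $(h+t)$-surface.

**Step 4: the limit.** The sets $E_t$ contain $T$ and are $(h+t)$-trapped, so they converge to $T$ by Step 1. By (Q4), a subsequence of their boundaries converges to an immersed stable $h$-surface.

Near a multiple point of the limit, $\partial E_t$ consists of ordered graphs. The thin layers between these graphs lie alternately inside and outside $E_t$. A layer outside $E_t$ is impossible: filling it over a disc of radius $r$ would save area $(2\pi+o(1))r^2$ at a cost of $O(r^3)+o_t(1)$. So there are exactly two sheets, with $E_t$ between them. In particular, the point is not on $\partial_-W$.

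By (E1), the multiple points form an open and closed subset of the limit, on which $h=0$. There $\nabla h=0$ as well, since $h\ge0$. A component of the image of this subset would therefore be a neck in $\operatorname{int}W$, which is impossible.

So the limit is embedded with multiplicity one, and it bounds $T$. The last assertion follows from (4.1) and the strong maximum principle. ∎

**Corollary 4.2.** *The following hold in the interior of $N_j$.*

(a) *Two disjoint connected surfaces, each with $H\ge0$ and $H\not\equiv0$, cannot each lie on the inner side of the other.*

(b) *Every closed immersed minimal surface meets the root.*

*Proof.* Let $W$ be the inner side of a connected surface with $H>0$, and take $h=0$. There are no interior necks, so Proposition 4.1 gives $T=\partial_-W$.

For (a), obtain $W$ from the first surface by (E2). The outer side of the second surface, together with $\partial_-W$, would be a larger trapped set. For (b), a connected minimal surface missing the root lies in such a $W$ by (E3). It would again give a larger trapped set. ∎

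**Truncation.** Let $\theta\ge0$ be smooth, with $|\nabla\theta|<3c/4$. Suppose that $\theta^{-1}([1,2])$ is compact and that $\pi/2$ is a regular value. Given $\theta_1<\pi/2$, choose a smooth $\beta$ with $\beta(t)=t$ for $t\le\theta_1$, $0\le\beta'\le1$ and $\sup\beta<\pi/2$. Then $h=c\tan(\beta\circ\theta)$ is $c$-admissible.

The mean curvature of $\{\theta=\theta_1\}$ stays bounded as $\theta_1\to\pi/2$. So $\{\theta\ge\theta_1\}$ satisfies (4.2) when $\theta_1$ is close enough to $\pi/2$. We call such an $h$ a *truncation* of $c\tan\theta$.

## 5. Foliating the complement of the largest trapped set

Call a smooth function $u$ *2-convex* if $\operatorname{tr}_\Pi\nabla^2u>0$ for every tangent 2-plane $\Pi$. If $\nabla u\ne0$ and $H_u>0$ on a compact set, then $e^{\Lambda u}$ is 2-convex there for large $\Lambda$. A regularized maximum of 2-convex functions is 2-convex.

A *cell* is a compact connected domain together with a Morse function that is locally constant on the boundary and has no critical points there.

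**Proposition 5.1.** *In Proposition 4.1, suppose that $h>0$ and $\Sigma'\subset\operatorname{int}W$. Then $P$ can be made a cell in which every leaf has area at most $\operatorname{Area}(\Sigma)$ and every regular leaf is a connected summand of $\Sigma$.*

*Proof.* We first find a 2-convex function $F$ on $P$ with $F=0$ and $\partial_\nu F>0$ on $\Sigma'$. Suppose there is none. Let $G_2P$ be the compact bundle of 2-planes over $P$. The linear space
$$\{(\operatorname{tr}_\Pi\nabla^2F,\ \partial_\nu F):F|_{\Sigma'}=0\}\subset C(G_2P\sqcup\Sigma')$$
then misses the open cone of positive functions. By Hahn–Banach there are nonnegative measures $\mu$ and $\sigma$, not both zero, such that
$$\int_{G_2P}\operatorname{tr}_\Pi\nabla^2F\,d\mu+\int_{\Sigma'}\partial_\nu F\,d\sigma=0\quad\text{whenever }F|_{\Sigma'}=0.\tag{5.1}$$

Let $Z\subset P$ be the projection of the support of $\mu$. Since $H=h>0$ on $\Sigma'$, the function $e^{\Lambda\operatorname{dist}(\cdot,\Sigma')}-1$ is 2-convex along $\Sigma'$ for large $\Lambda$. So (5.1) shows that $Z\not\subset\Sigma'$.

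We claim that no function $u$ that is 2-convex at a point $x\in Z\setminus\Sigma'$ has a local maximum on $Z$ at $x$. Otherwise we may make the maximum strict. Compose $u$ with a convex nondecreasing function that vanishes below $u(x)-\eta$ and has positive derivative at $u(x)$. For small $\eta$, the result can be cut off outside a small ball about $x$ without changing it near the part of $Z$ in that ball. The function $F$ so obtained has $\operatorname{tr}_\Pi\nabla^2F\ge0$ over $Z$, with strict inequality near $x$. This contradicts (5.1) and proves the claim.

Applying the claim to $e^{-\Lambda\operatorname{dist}(\cdot,\Sigma)}$ gives $Z\cap\Sigma=\emptyset$. Applying it to $e^{\Lambda u}$ shows that $Z$ satisfies (4.2) away from $\Sigma'$. So $T\cup Z$ is $h$-trapped, and therefore $Z\subset T\cap P=\Sigma'$. This contradiction shows that $F$ exists.

Let $d=\operatorname{dist}(\cdot,\Sigma)$, and choose a collar $\{d\le\tau\}$ on which $e^{-\Lambda d}$ is 2-convex. On this collar, replace $F$ by the regularized maximum of $F$ and $B(e^{-\Lambda d}-e^{-\Lambda\tau/2})$, with $B$ large. Then perturb in the interior to obtain a Morse function $f$. It is 2-convex and constant on $\Sigma$ and on $\Sigma'$, with $\partial_\nu f>0$ on both. Its maximum is attained exactly on $\Sigma$.

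The field $\nabla f/|\nabla f|$ has positive divergence. Apply the divergence theorem on $\{f>t\}$, removing small balls about the critical points. This gives $\operatorname{Area}(f^{-1}(t))\le\operatorname{Area}(\Sigma)$.

By 2-convexity, every critical point has index $0$ or $1$. So as $t$ increases, the level sets change only by acquiring new components and by attaching tubes. They end at $\Sigma$, so every regular leaf is a connected summand of $\Sigma$. ∎

## 6. Cutting a mean convex region into cells

**Lemma 6.1 (one step).** *Let $(c,\ell)$ be $(\frac32,1.4)$ or $(\frac98,1.9)$, and let $\eta>0$. Let $W$ be a region in $N$. Let $b=c\tan\theta_b$ be $c$-admissible and compactly supported, and suppose (4.1) holds for $b$.*

*Then there is a cell $P$ as in Proposition 5.1 that lies within distance $\ell$ of $\Sigma$. Its boundary is $\Sigma\sqcup\Sigma'$, where $\Sigma'\subset\operatorname{int}W$ is a stable $h$-surface, $h$ is $c$-admissible, and*
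$$\theta_b<\arctan(h/c)<\theta_b+\tfrac{\pi}{2\ell}\operatorname{dist}(\cdot,\Sigma)+\eta .\tag{6.1}$$
*Each component of $\overline{W\setminus P}$ is a region whose top is a single component of $\Sigma'$.*

*Proof.* In both cases $\ell>2\pi/(3c)$. So the function
$$\theta_*=\max\{\theta_b,\tfrac\pi{2\ell}\operatorname{dist}(\cdot,\Sigma)\}$$
has Lipschitz constant less than $3c/4$. Choose a smooth $\theta$ with $\theta_*<\theta<\theta_*+\eta$ and $|\nabla\theta|<3c/4$, having $\pi/2$ as a regular value. Let $h$ be a truncation of $c\tan\theta$ with $\theta_1>\max\theta_b$.

Then (6.1) holds. After decreasing $\eta$, condition (4.1) holds for $h$. The trapped set $\{\theta\ge\theta_1\}\cup\partial_-W$ contains every point at distance at least $\ell$ from $\Sigma$.

Apply Propositions 4.1 and 5.1. No component of $\Sigma'$ lies in $\partial_-W$, because $H\le b<h$ there. The last assertion holds because $P$ is connected and every component of $\Sigma'$ separates $N$. ∎

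We call the components of $\overline{W\setminus P}$ the *children* of $W$.

To handle blocks that are not rooted, we must allow one more kind of boundary. A *wall* is a pair $(V,b)$ with the following properties.

* The function $b$ is compactly supported and $\frac98$-admissible on $N$.
* The set $V$ is the inner side of a small $b$-surface $\Sigma_V\subset\operatorname{int}N$ on which $b\not\equiv0$, and $p\in\operatorname{int}V$.
* Let $\Gamma\subset\operatorname{int}N$ be a connected $b$-surface with $\operatorname{diam}\Gamma\le3$, with $b\not\equiv0$ on $\Gamma$, and with $p$ on its inner side. Then $\Gamma\subset V$.

Call a leaf *tame* if it has diameter less than $D$ and area less than $2\pi$, and is $S^2$ or $\mathbb{RP}^2$ when regular.

**Proposition 6.2.** *Let $W$ be a region in $N$ whose top satisfies $H>0$ and $\operatorname{diam}\Sigma<3.17$. Assume one of the following:*

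(i) *$\partial_-W\subset\partial N$;*

(ii) *there is a wall $(V,b)$ with $W\cap V=\Sigma_V$, $\partial_-W\subset\partial N\cup\Sigma_V$, and $b=0$ on $\Sigma$.*

*Then $W$ is a locally finite union of cells with disjoint interiors, whose boundary components other than $\Sigma$ are small. The cell containing $\Sigma$ has diameter less than $D$ and is as in Proposition 5.1. All other cells have tame leaves. The cells meeting $\partial_-W$ are product collars.*

*Proof.* Apply Lemma 6.1 with $c=\frac98$ to $W$, then to its children, and so on. In generation $k\geq0$ take $\eta\le2^{-k}$. Use the function $b$ of the wall for regions containing $\Sigma_V$, and use $b=0$ for all other regions. The iteration is legitimate because $H=h>b$ on the top of each child.

By (2.2), all new tops are small. Each cell has diameter less than $3.17+2(1.9)<D$. By Proposition 5.1, every cell after the first has tame leaves.

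We stop at a child if it is the collar between a component of $\partial_-W$ and a normal graph $u$ such that all the graphs $tu$, $0\le t\le1$, are small. These graphs make the collar a cell with tame leaves.

It remains to show that a compact connected set $C\subset W$ containing $\Sigma$ meets only finitely many of the regions. This implies both that the cells cover $W$ and that they are locally finite.

Suppose not. Each region has finitely many children, so there is an infinite chain $W_0\supset W_1\supset\cdots$ of successive children meeting $C$. Their tops $\Sigma_k$ also meet $C$, so they stay in a compact set. For large $k$, the same function $b$, possibly zero, is used along the chain.

*Convergence.* We have
$$\max_{\Sigma_{k+1}}\operatorname{dist}(\cdot,\Sigma_k)\to0 .$$
Indeed, a point of $\Sigma_{k+1}$ at distance at least $\delta$ from $\Sigma_k$ is at distance at least $\delta$ from all earlier tops, since $\Sigma_k$ separates. By compactness, this happens for only finitely many $k$.

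By (6.1), $H-b\to0$ uniformly on $\Sigma_k$. By admissibility, the gradients of the prescribing functions are bounded along these surfaces. So by (Q4) a subsequence converges to a connected immersed $b$-surface $\iota:\Gamma\to W$. Each $\Sigma_k$ in the subsequence is eventually the normal graph over $\iota$ of a function $u_k$, and $u_k\to0$ in $C^2$.

*The convergence is one-sided.* The image of $\iota$ lies in $W_{k+1}$, which is disjoint from $\Sigma_k$. So $u_k$ never vanishes. Take $x\in\iota(\Gamma)$ and a short normal geodesic through $x$. At the intersection with $\Sigma_k$ nearest to $x$, the normal $\nu$ points away from $x$, because $x\in W_k$. Hence $u_k$ is positive somewhere, and therefore everywhere.

It follows that $\nu$ points away from $x$ at every intersection of this geodesic with $\Sigma_k$. So there is at most one intersection on each side of $x$. At a multiple point of $\iota$ there are therefore exactly two sheets, with $W_k$ between them. By (E1), either $\iota$ is an embedding, or it doubly covers an embedded minimal surface on which $b=0$.

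*Identification of the limit.* Suppose first that $b\equiv0$ on $\Gamma$. Then $\Gamma$ is stable. Otherwise the highest graph $t\phi\le u_k$ from (E3) would have $H<0$ with respect to $\nu$. It would touch $\Sigma_k$, which has $H>0$, from the inner side, and this is impossible. So $\iota(\Gamma)$ is a neck, and hence a component of $\partial N$.

Suppose next that $b\not\equiv0$ on $\Gamma$. Then $\Gamma$ is embedded, and it misses $\partial N$ by the maximum principle. Every $W_k$ contains $\Sigma_V$, so $p$ is on the inner side of $\Gamma$. The wall property gives $\Gamma\subset V\cap W=\Sigma_V$.

In both cases the limit is a component of $\partial_-W$, which is small. So for large $k$ the region $W_k$ is a collar at which we would have stopped. This is a contradiction. ∎

## 7. Blocks that are not rooted

**Proposition 7.1.** *If $N$ is not rooted, it is a locally finite union of cells with disjoint interiors, tame leaves and small boundary components. The cells meeting $\partial N$ are product collars.*

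*Proof.* Let $C\ni p$ be compact and connected. We first construct a wall with $C\subset V\setminus\Sigma_V$.

Put $c=\frac98$. Choose a compactly supported $\theta\ge0$ with $|\nabla\theta|<3c/4$, with $\theta>\pi/2$ on $C$, and with $\pi/2$ a regular value. Let $b$ be a truncation of $c\tan\theta$. Take $j$ so large that $\operatorname{supp}b\subset B(p,j-30)$.

The root of $N_j$ misses $B(p,j-20)$. Push it slightly toward the side containing $p$, using (E3). This gives a compact region $W\subset N_j$ containing $B(p,j-21)$, whose top has $H>0=b$.

Let $T$ be the largest $b$-trapped set in $W$. It contains a neighbourhood of $C$. Let $T_0$ be the component of $T$ containing $C$. By Proposition 4.1 and separation, $T_0$ is the inner side of a connected stable $b$-surface $\Sigma_V$. This surface is not a neck, so $b\not\equiv0$ on it. By (2.2), it is small and lies in $B(p,j-25)$. Let $V$ be its inner side in $N$.

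Let $\Gamma$ be as in the definition of a wall. Then $\Gamma\subset B(p,j-25)$. By Corollary 4.2(a), its inner side in $N_j$ misses the top of $W$, and so lies in $W$. Together with $\partial_-W$, this inner side is $b$-trapped. It is connected and contains $p$, so it lies in $T_0$. Hence $\Gamma\subset V$, and $(V,b)$ is a wall.

Now choose walls $(V_n,b_n)$ inductively so that $V_{n+1}\setminus\Sigma_{V_{n+1}}$ contains $B(p,n)$, $\Sigma_{V_n}$ and $\operatorname{supp}b_n$. Corollary 4.2(a), applied in a large model, gives $V_n\subset V_{n+1}$. So $N$ is the locally finite union of the regions $V_1$ and $\overline{V_{n+1}\setminus V_n}$.

By (E2), we can remove a thin collar with small leaves from the top of each region so that the new top has $H>0$. Proposition 6.2 applies to what remains. ∎

## 8. Rooted blocks

A *core* is a cell $Q\subset\operatorname{int}N$ of diameter less than $4.19$ whose boundary has $H>0$ with respect to the normal pointing into $Q$.

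Suppose $N$ is rooted. By (Q3) and (E3), a thin neighbourhood of the root is a core foliated by graphs over the root. We call it the *product core*, and use it for Theorem B. For Theorem A we need a different core.

**Proposition 8.1.** *A rooted block contains a core all of whose leaves have area less than $4\pi$.*

*Proof.* **Step 1: an immersed sphere.** Fix $j$ such that the root of $N_j$ meets $B(p,j-20)$. By the classification of closed three-manifolds with $R>0$, the manifold $X_j$ has a finite regular orientable cover with free fundamental group.

The chosen necks of $X_j$ lift to stable spheres. Cut the cover along these spheres, and let $\tilde N$ be a component lying over $N_j$. Its fundamental group is finite and injects into a free group, so it is trivial. Write $N_j=\tilde N/G$, with $G$ finite.

Extend the lifted necks to a maximal family. Every resulting block in $\tilde N$ is simply connected. So (Q5) gives an index one minimal sphere $S\subset\operatorname{int}\tilde N$. Its image $Z\subset N_j$ meets the root, by Corollary 4.2(b). Hence (Q3) gives
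$$Z\subset B(p,j-10)\subset N,\qquad\operatorname{diam}Z\le4\pi/3,\qquad\operatorname{Area}(S)<4\pi .$$

**Step 2: a function near $Z$.** Choose a smooth function $s$ on $\tilde N$ with zero set $S$, such that for small $|t|$ the level $\{s=t\}$ is the graph $t\phi$ of (E3). Define
$$\chi(v)=\tanh(\tan v)\quad\text{for }|v|<\pi/2,$$
and extend $\chi$ smoothly by $\pm1$. Put $\psi=-\log\chi$ on $(0,\infty)$.

The function $\psi_0=-\log\tanh$ satisfies $\psi_0''\ge2|\psi_0'|$. Since $\sec^2v\ge2\tan v$, it follows that
$$\psi''(v)\ge\sec^2v\,|\psi'(v)|>0\qquad(0<v<\pi/2).\tag{8.1}$$
For small $\tau>0$, define the $G$-invariant function
$$F=\prod_{\gamma\in G}\chi(s\circ\gamma/\tau).$$
Away from its zeros, $-\log|F|=\sum_\gamma\psi(|s\circ\gamma|/\tau)$.

Let $\Pi$ be a 2-plane at a point near $S$ but not on it, and put $\alpha=\big|ds|_\Pi\big|$. By (E3),
$$\operatorname{tr}_\Pi\nabla^2(-|s|)\ge\kappa|s|-C\alpha$$
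for some constants $\kappa,C>0$. Writing $v=|s|/\tau<\pi/2$ and using (8.1), we get
$$\operatorname{tr}_\Pi\nabla^2\big(\psi(|s|/\tau)\big)\ge\frac{|\psi'(v)|}{\tau}\Big(\frac{\sec^2v}{\tau}\alpha^2-C\alpha+\kappa\tau v\Big).$$
The right side is positive when $4\kappa v\sec^2v>C^2$. This holds on an interval $[v_0,\pi/2)$ that does not depend on $\tau$.

Choose a regular value $m\in(\chi(v_0),1)$ of $|F|$. On $\{|F|=m\}$ every factor has absolute value at least $m$, and some factor has absolute value less than $1$. So $-\log|F|$ is 2-convex there.

Let $Q\subset N_j$ be the component of $\{|F|\le m\}$ containing $Z$. Its boundary has $H>0$ for the inward normal. It lies within distance $O(\tau)$ of $Z$, so $\operatorname{diam}Q<4.19$ for small $\tau$.

Let $F_i\to F$ smoothly, where each $F_i$ is a Morse function on $Q$ that equals $F$ near $\partial Q$. It remains to bound the areas of the level sets of $F_i$. We work in the preimage $\tilde Q\subset\tilde N$, and call the surfaces $\gamma S$, indexed by $\gamma\in G$, *sheets*. They need not be transverse or distinct.

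**Step 3: counting points on lines.** Fix $\delta>0$ and a point $x$ on some sheet. The average of $|\langle n,e\rangle|$ over unit vectors $e$ does not depend on the unit vector $n$. Approximating this average by a finite sum gives vectors $e_1,\dots,e_r$, transverse to all sheets through $x$, such that
$$1<\sum_a|\langle n,e_a\rangle|<1+\delta\quad\text{for all unit vectors }n.\tag{8.2}$$
Extend them as constant fields on a coordinate ball about $x$. Take the ball so small that (8.2) persists, that the other sheets miss its closure, and that $|e_a(s\circ\gamma)|$ is bounded below whenever $s(\gamma x)=0$.

Consider a coordinate line in a direction $e=e_a$. Let $J$ be a component of its intersection with $\tilde Q$ that meets a fixed smaller ball. Then $J$ has length $O(\tau)$. Let $k$ be the number of sheets that $J$ crosses, so that $F|_J$ has exactly $k$ zeros counted with multiplicity.

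Along $J$, each nonzero term of $-\log|F|$ has second derivative at least $\tau^{-1}|\psi'|(\kappa'/\tau-C')$, by (8.1). Here $\kappa',C'>0$ do not depend on $\tau$. So for small $\tau$, the function $-\log|F|$ is strictly convex on $J$ away from the zeros of $F$.

Consequently $(F|_J)'$ has exactly one zero between consecutive zeros of $F$, and that zero is simple. It has no zero on the two end intervals of $J$, including the endpoints. So $(F|_J)'$ has $k-1$ zeros counted with multiplicity. By Rolle's theorem, for large $i$ the function $F_i|_J$ takes each value at most $k$ times.

The derivative $e(F)$ vanishes only to finite order along these lines. By compactness, for large $i$ the number of solutions of $F_i=t$ on a line is therefore bounded uniformly in the line, in $t$ and in $i$.

**Step 4: the area bound.** Let $L_{i,t}=\{F_i=t\}\subset\tilde Q$, with unit normal $n$. Let $\omega\ge0$ be smooth and supported in the smaller ball. Apply the area formula to the projection along $e$. Step 3 and dominated convergence give
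$$\limsup_{i\to\infty}\ \sup_t\int_{L_{i,t}}\omega\,|\langle n,e\rangle|\le\sum_{\gamma\in G}\int_{\gamma S}\omega\,|\langle\nu,e\rangle|+O(\tau).$$
The error term comes from the variation of $\omega$ and of the volume density along each $J$.

Sum over the directions $e_a$, and over a finite partition of unity near the sheets, chosen independently of $\tau$. Using (8.2) and dividing by $|G|$, we obtain in $Q$
$$\limsup_{i\to\infty}\ \sup_t\operatorname{Area}(F_i^{-1}(t))\le(1+\delta)\operatorname{Area}(S)+O(\tau).$$
Choose $\delta$ small, then $\tau$ small, then $i$ large. The cell $(Q,F_i)$ is the required core. ∎

## 9. Proofs of the theorems

### Two modifications of Morse functions

**Straightening.** Near a boundary component of a cell, the leaves are graphs $t=u(x,\sigma)$. Here $t$ is the distance to the boundary, $\sigma$ is the absolute difference from the boundary value, $u(x,0)=0$, and $\partial_\sigma u>0$. Replace $u$ by
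$$(1-\zeta(\sigma))\kappa\sigma+\zeta(\sigma)u,$$
where $\kappa>0$ satisfies $\kappa\sigma\le u$, and $\zeta$ is a nondecreasing cutoff that vanishes near $0$ and equals $1$ beyond a small value.

The new leaves still form a foliation, and they are arbitrarily $C^1$-close to the boundary. The new function is affine in $t$ near the boundary. We straighten all cells in this way, which preserves all strict bounds. Two cells that meet in exactly one boundary component can then be merged into one cell, after an affine change of one of the two functions.

**Lemma 9.1 (folds;** compare [LW, §4]**).** *Let $S$ be a sphere or projective plane, one- or two-sided, with area less than $2\pi$. Suppose that $f=\mathrm{const}\pm t^2$ near $S$, where $t$ is the normal distance. Then $f$ can be made Morse by a change in an arbitrarily thin neighbourhood of $S$, so that the new leaves have area less than $4\pi$. The new regular leaves are spheres, projective planes, tori or Klein bottles. They are spheres if $S$ is a sphere.*

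*Proof.* Let $m:S\to[0,1]$ be a Morse function with the least possible number of critical points. On $\{|t|\le\tau\}$, replace $t^2$ by $t^2+\eta\,\xi(t^2)m(x)$. Here $\xi$ is a cutoff equal to $1$ near $0$, and $\eta\ll\tau^2$. The only critical points are those of $m$ on $S$, and they are nondegenerate.

Levels that meet $\{\xi\ne1\}$ are $C^1$-close to distance surfaces of $S$. Every other level has the form $t=\pm\sqrt{a-\eta m}$. The function $\sqrt{(a-\eta m)_+}$ has oscillation at most $\sqrt\eta$, and the level curves of $m$ have bounded length. By the coarea formula, its total variation is $O(\sqrt\eta)$. So every level has area at most $2\operatorname{Area}(S)+o(1)<4\pi$.

The regular sublevel sets of $m$ are discs, Möbius bands or $S$ itself. The regular leaves are boundary components of interval bundles over these sets, which gives the stated topological types. ∎

### Decomposing a rooted block

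Use the core $Q$ of Proposition 8.1 for Theorem A, and the product core for Theorem B. Its leaves have area less than $A$, where $A=4\pi$ in the first case and $A=16\pi/3$ in the second.

By separation, each component of $\overline{N\setminus Q}$ is a region whose top is a single component of $\partial Q$. Apply Lemma 6.1 to it once, with $c=\frac32$ and $b=0$. The resulting cell has diameter less than
$$4.19+2(1.4)=D .$$
By (2.2), the tops of its children are spheres or projective planes of diameter less than $3.17$. Apply Proposition 6.2 to each child.

Merge $Q$ with the first two generations of cells, one cell at a time. This decomposes $N$ into cells whose boundary components are all small. By Proposition 5.1, all leaves have area less than $A$ and diameter less than $D$. With the product core, each regular leaf is a sphere, a projective plane, or a connected summand of the root.

### Assembling the function

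Together with Proposition 7.1, this decomposes every block. All cells embed in $M$, except for the collars at one-sided necks. The image of such a collar is a tubular neighbourhood of the neck. We reparametrize its function to be $\mathrm{const}\pm t^2$ near the neck and apply Lemma 9.1, which makes this neighbourhood a cell.

Now $M$ is a locally finite union of cells $Q_1,Q_2,\dots$ that meet along small surfaces. Add constants so that the function on $Q_i$ is at least $i$.

Consider a thin collar of a surface shared by $Q_i$ and $Q_k$. After straightening, both functions depend only on the normal coordinate $t$. Join them by a smooth function of $t$ that is at least $\min(i,k)-\frac12$ and has finitely many critical points, near each of which it has the form $\mathrm{const}\pm(t-t_0)^2$. Apply Lemma 9.1 at each critical surface.

The result is a Morse function $f:M\to[0,\infty)$. It is proper, because each sublevel set meets only finitely many cells. Its leaves have area less than $A$ and diameter less than $D$. This proves the existence statement of Theorem A and the first statement of Theorem B.

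### The remaining statements of Theorem B

By (Q3), we may take $A=4\pi$ for the product cores unless some rooted block has a torus or a two-sided projective plane as its root.

Suppose the model $N_j$ of a rooted block is orientable. Let $Q'$ be the union of the product core and the first generation of cells. It lies in both $N$ and $N_j$, it is bounded by spheres, and it contains a Heegaard surface of $N_j$. So $\pi_1(Q')\to\pi_1(N_j)$ is both injective and surjective. Since $Q'$ is bounded by spheres, $\pi_1(Q')$ also injects into $\pi_1(M)$.

If the root is a torus, then $Q'$ is a punctured nontrivial lens space, and $M$ has that lens space as a summand. This proves the second statement.

If $\pi_1(M)$ is torsion-free, then $M$ contains no projective plane and each finite group $\pi_1(Q')$ is trivial. So all roots in $M$, all necks and all small surfaces are spheres. Hence all regular leaves are spheres. ∎

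### Sharpness in Theorem A

Fix $r<1$ and a small $\delta>0$. Let $\Omega$ be the round sphere $S^3_r$ with a ball $B_\delta$ removed, and put $v=\operatorname{Vol}S^3_r$. Attaching a thin half-cylinder by the Gromov–Lawson construction [GL2] gives a complete metric on $\mathbb R^3$ with $R>6$ that contains $\Omega$ isometrically.

The leaf space of any proper Morse function on $\mathbb R^3$ is a locally finite tree. Push the volume measure of $\Omega$ forward to this tree, and take a median point. This gives a leaf $\Gamma$ such that every component $U_i$ of $\operatorname{int}\Omega\setminus\Gamma$ has volume at most $v/2$.

The isoperimetric inequality on $S^3_r$ gives $\operatorname{Per}(U_i)\ge8\pi r^2\operatorname{Vol}(U_i)/v$. Summing over $i$,
$$2\operatorname{Area}(\Gamma)+\operatorname{Area}(\partial B_\delta)\ge8\pi r^2\operatorname{Vol}(\Omega)/v .$$
As $\delta\to0$ and $r\to1$, this lower bound for $\operatorname{Area}(\Gamma)$ tends to $4\pi$. ∎
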